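# Solving General Unique Games over Johnson Graphs and High-Dimensional Expanders

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an algorithm for Unique-Games with arbitrary permutation constraints over the Johnson graph $J(n,\ell,\alpha\ell)$. Suppose the instance has value at least $c$, and $n/\ell$ exceeds a constant depending on $c$ and $\alpha$. The algorithm finds an assignment of value $2^{-O(r\log 2r)}$, where $r=\max\{1,\ln(1/c)/\alpha\}$. Its running time is a polynomial of absolute degree in the size of the instance.

The previous algorithm, due to Bafna and Minzer, requires affine constraints, has a running-time exponent that grows with $\ell$ and the alphabet size, and guarantees value $2^{-O(r^2)}$. Our result answers their first open problem for Johnson graphs, and it extends to high-dimensional expanders. The proof replaces global hypercontractivity by an entropy argument about short paths.

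When $\ell$ and the alphabet size are constant, we also give an approximation scheme for every 2-CSP over the Johnson graph, for every $\alpha$.

## 1 Introduction

### 1.1 Unique-Games

**Definition.** A Unique-Games (UG) instance $\Psi$ consists of a symmetric distribution on edges $(x,y)\in V\times V$, an alphabet $\Sigma$, and permutations $\pi_{xy}=\pi_{yx}^{-1}$ of $\Sigma$. An assignment $F\colon V\to\Sigma$ satisfies $(x,y)$ if $\pi_{xy}(F(x))=F(y)$. Its value is the probability that it satisfies a random edge, and $\mathrm{val}(\Psi)$ is the largest value of an assignment. The instance is *affine* if $\Sigma=\mathbb Z_q$ and every $\pi_{xy}$ is a shift.

Khot [Kho02] conjectured that it is NP-hard to distinguish value close to $1$ from value close to $0$. A proof was recently announced [Ope26], and nothing here depends on it. We study the complementary question of which constraint graphs make the problem easy. Expanders are the classical example [AKK+08, MM10].

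### 1.2 Unique-Games over Johnson Graphs

The Johnson graph $J(n,\ell,s)$ has vertex set $\binom{[n]}{\ell}$, and $x,y$ are adjacent if $|x\cap y|=\ell-s$. Write $\alpha=s/\ell$. When $\alpha$ is constant and $n\gg\ell$, this graph is not a small-set expander: an edge leaving a vertex that contains a given element keeps that element with probability $1-\alpha$. Global hypercontractivity [KMMS18] says that sets of this kind account for all failures of small-set expansion.

Bafna, Barak, Kothari, Schramm and Steurer [BBK+21] used this fact to solve affine instances of value close to $1$, with a guarantee that decays with $\ell$. Their algorithm was extended to high-dimensional expanders in [BHKL22]. Bafna and Minzer [BM24] removed the dependence on $\ell$ and allowed any constant value $c>0$. To our knowledge theirs is the best result to date. It has three limitations. Throughout, let
$$r=\max\{1,\ \ln(1/c)/\alpha\}.$$

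1. The constraints must be affine. Problem 1 of [BM24] asks to remove this assumption.
2. The running time is $n^{D}$ with $D=\ell^{\mathrm{poly}(|\Sigma|\ell^{1/c})}$, so it is polynomial only for constant $\ell$ and $|\Sigma|$.
3. For $\alpha\le 1/2$, the stated guarantee is $2^{-O(r^2)}$. For $c=1-\varepsilon$, a separate analysis gives $\mathrm{poly}(\varepsilon)\,2^{-O(\sqrt\varepsilon/\alpha)}$.

### 1.3 Our Results

Our main theorem removes the first two limitations and improves on the third.

**Theorem 1.1.** *There is an absolute constant $C$ and a deterministic algorithm with the following guarantee. Let $\Psi$ be any UG instance over $J(n,\ell,\alpha\ell)$ with $\mathrm{val}(\Psi)\ge c$, where $n\ge(2r)^{Cr}\ell$. Given $\Psi$ and $c$, the algorithm runs in time $\big(\binom n\ell|\Sigma|\big)^{C}$ and finds an assignment of value at least $(2r)^{-Cr}$.*

The analysis in [BM24] also assumes that $n$ is sufficiently large. For fixed $\alpha$ and small $c$, the guarantee improves from $c^{O(\log(1/c))}$ to $c^{O(\log\log(1/c))}$.

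For $c=1-\varepsilon$ and $\varepsilon\ge2\alpha$, the exponent $\sqrt\varepsilon/\alpha$ becomes $(\varepsilon/\alpha)\log(\varepsilon/\alpha)$. This is an improvement unless $\alpha$ is exponentially small in $1/\sqrt\varepsilon$. For $\varepsilon\le 2\alpha$, our guarantee is an absolute constant.

The same algorithm works over high-dimensional expanders. The terminology is recalled in Section 4.

**Theorem 1.2.** *There is an absolute constant $C$ such that the following holds. Let $\mathcal X$ be a two-sided $\gamma$-local-spectral expander with $\gamma\le\alpha\ell^{-2}(2r)^{-Cr}$. Let $G$ be the down-up walk or the partial swap walk that replaces $\alpha\ell$ elements of an $\ell$-element face. Given $c$ and any UG instance over $G$ of value at least $c$, one can find an assignment of value at least $(2r)^{-Cr}$. The running time is a polynomial of absolute degree in the length of the input, which lists all faces of $\mathcal X$.*

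Finally, in the regime where the algorithm of [BM24] takes polynomial time, one can get arbitrarily close to the optimum. A 2-CSP allows an arbitrary relation on each edge.

**Theorem 1.3.** *For all $\ell$, $|\Sigma|$ and $\delta>0$ there is $D$ such that the following holds for every $1\le s\le\ell$. A randomized algorithm running in time $n^{D}$ finds, for any 2-CSP $\Psi$ over $J(n,\ell,s)$ with alphabet $\Sigma$, an assignment of expected value at least $\mathrm{val}(\Psi)-\delta$.*

Our bound on $D$ is of Ackermann type. Theorem 1.3 shows that for constant $\ell$ and $|\Sigma|$ no loss in terms of $\alpha$ is needed, contrary to the informal argument in [BM24, Section 1.3]. It can be seen as a constructive counterpart of a theorem of Karpinski and Markó [KM15], who show that similar maxima over hypergraph colourings can be estimated by sampling.

We obtain no result for the Grassmann graph, which [BM24] also considers.

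### 1.4 Techniques: Short Paths in Place of Hypercontractivity

**The approach of [BBK+21, BM24].** These works compare two samples from a sum-of-squares (SoS) pseudodistribution and partition the vertices according to the shift between them. This step needs affine constraints. Hypercontractivity then shows that a part is dense in some *link*, meaning the set of vertices that contain a fixed set $a$. A given link may work with probability only $\ell^{-O(r)}$, and conditioning on such an event requires high SoS degree.

**Our approach.** We study the edges satisfied by one fixed good assignment. Labels propagate correctly along any path of such edges, whatever the permutations are. We would therefore like many short satisfied paths with nearly independent endpoints.

A random walk of length $t$ does not provide them, because about $(1-\alpha)^t\ell$ elements of its first vertex *survive*. Instead, we run two walks from a common vertex, coupled so that their survivors are disjoint. We call the resulting path a *bridge*. Its endpoints are nearly independent.

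It may happen that no bridge is satisfied. For example, the satisfied edges may be those that preserve the smallest element of a vertex. We show that this obstruction disappears in a suitable link.

1. We choose the link to maximize a weighted eigenvalue. In this link, the satisfied edges do not preserve any one element for long.
2. We show that the survivors of a walk along satisfied edges are then almost distributed as those of an ordinary walk, after only $O(\alpha^{-1}\log 2r)$ steps. This is the main new step. It implies that a noticeable fraction of bridges is satisfied.
3. The bridges form an expander, so SoS of degree six finds a good assignment to the link. We remove the link and repeat.

**Ideas taken from earlier work.** Our walk along satisfied edges is the maximal-entropy chain of Parry [Par64]. The choice of link resembles the passage to a spread or global restriction in [ALWZ21, KLLM21]. Bridges resemble the Z-test of [IKW12]. The rounding combines the tensored vectors of [AKK+08] with conditioning as in [BRS11, BBK+21]. Removing links one at a time follows [BBK+21, BM24]. Other known tools are credited where they appear.

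### 1.5 Open Problems

**Problem 1.** Does Theorem 1.1 hold for the Grassmann graph? Its diameter grows with $\ell$, so it has no short bridges.

**Problem 2.** Can the guarantee be improved to $2^{-O(r)}$? Can the exponent in Theorem 1.3 be made independent of $\ell$ when $\alpha$ is fixed?

## 2 Preliminaries

**Notation.** Logarithms are natural. We write $\mathrm{KL}$ for relative entropy and $\mathrm{TV}$ for total variation distance. Pinsker's inequality states that $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$. The *correlation* $\mathrm{cor}(Y;Y')$ is the least $\xi\ge0$ such that $|\mathrm{Cov}(f(Y),g(Y'))|\le\xi\|f\|_2\|g\|_2$ for all real functions $f,g$.

### 2.1 Walks, Links and Bridges

An *$(\ell,s)$-walk* $G$ is a distribution on triples $(x,b,y)$ of subsets of a finite set, called *steps*, with the following properties:

- $|x|=|y|=\ell$ and $b\subseteq x\cap y$.
- The distribution is invariant under exchanging $x$ and $y$.
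- Given $x$, the set $b$ is a uniform $(\ell-s)$-subset of $x$.

Let $\mu$ be the law of $x$ and $V$ its support. The law of $(x,y)$ is the constraint graph. The Johnson graph is an example, with $b=x\cap y$.

**Links.** Let $V_a=\{x\in V:x\supseteq a\}$. For $x\in V_a$,
$$\Pr[a\subseteq b\mid x]=\rho_{|a|}:=\binom{\ell-|a|}{s}\Big/\binom{\ell}{s}\le e^{-|a|s/\ell}.$$
If $\Pr[a\subseteq b]>0$, the *link* $G_a$ is obtained by conditioning on $a\subseteq b$ and deleting $a$ from all three sets. It is an $(\ell-|a|,s)$-walk. We identify its vertex set with $V_a$, and its vertex measure is $\mu$ conditioned on $V_a$.

**Survivors.** The *survivors* of a walk $x_0,b_1,x_1,\dots,b_t,x_t$ are $W_t=b_1\cap\dots\cap b_t$.

For $|Z|\le\ell$, let $\theta_t(Z)$ be the law of the intersection of $Z$ with $t$ independent uniform $(\ell-s)$-subsets of an $\ell$-set containing $Z$. The choice of this $\ell$-set does not matter. If $Z\subseteq x_0$, then $(Z\cap W_j)_j$ is a Markov chain with kernel $\theta_1$. In particular $W_t\sim\theta_t(x_0)$, so the law of $|W_t|$ does not depend on $x_0$, and $W_t$ is uniform given its size.

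**Bridges.** Let $k\le\ell/2$ be a possible value of $|W_t|$. A *$(t,k)$-bridge* is sampled as follows.

1. Sample $m\sim\mu$ and a uniform pair $A,B$ of disjoint $k$-subsets of $m$.
2. Run two independent $t$-step walks from $m$, conditioned on $W_t=A$ and on $W_t=B$ respectively. Call their endpoints $z$ and $y$.
3. Take one further step, from $y$ to $y'$. The edge $e=(y,y')$ is the *last edge*.

Each of the two walks is distributed as a stationary walk conditioned on $|W_t|=k$. This event is invariant under time reversal and independent of the starting vertex. Hence $z\sim\mu$, $y\sim\mu$, and $e$ is a random edge of $G$. The *correlation of the bridge* is $\mathrm{cor}(z;y)$. By the Markov property, it equals $\mathrm{cor}(z;e)$.

### 2.2 Tilted Walks

A *weight* is a symmetric function $h\colon V\times V\to[0,1]$ that is positive on some edge. For a set $a$, define
$$T_af(x)=\mathbb E\big[1_{a\subseteq b}\,h(x,y)f(y)\mid x\big],\qquad \lambda_a=\|T_a\|_{L^2(\mu)\to L^2(\mu)}.$$
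The operator $T_a$ is self-adjoint and has nonnegative entries. By Cauchy–Schwarz, $\lambda_a\le\rho_{|a|}$. We call $\lambda=\lambda_\emptyset$ the *eigenvalue* of $h$. We say that $h$ is *$\alpha$-mobile* if $\lambda_{\{i\}}\le e^{-\alpha/2}\lambda$ for every element $i$.

By Perron–Frobenius, there is $\phi\ge0$ with $\|\phi\|_2=1$ and $T_\emptyset\phi=\lambda\phi$. The *tilted walk* starts from $\phi^2\mu$. Its step from $x$ has density $h(x,y)\phi(y)/(\lambda\phi(x))$ with respect to the ordinary step from $x$. It is stationary and reversible, and we write $\Pr_h,\mathbb E_h$ for its probabilities and expectations.

Put $K=\ln(1/\lambda)$. By stationarity, the average relative entropy of a tilted step from an ordinary step is
$$\mathbb E_h\ln\frac{h(x,y)\phi(y)}{\lambda\phi(x)}=K-\mathbb E_h\ln\frac1h .$$
This quantity is nonnegative and at most $K$. Let $\beta_x$ be the law of $b$ in a tilted step from $x$. Using data processing for the second inequality, we get
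$$\mathbb E_h\ln(1/h)\le K,\qquad \mathbb E_{x\sim\phi^2\mu}\,\mathrm{KL}(\beta_x\,\|\,\text{uniform})\le K.\tag{1}$$

### 2.3 Information Theory

We need a Shearer inequality for subsets of fixed size. The inequality and its semigroup proof come from [CLL06, BCLM11]. We include the proof for completeness.

**Lemma 2.1.** *Let $\mathsf u$ be the uniform distribution on the $j$-subsets $b$ of a set $x$, and let $\beta$ be any distribution on them. Let $Z\subseteq x$ be a random set with $\Pr[i\in Z]\le\eta$ for all $i$. For fixed $Z$, let $\beta_Z,\mathsf u_Z$ be the corresponding laws of $b\cap Z$. Then*
$$\mathbb E_Z\,\mathrm{KL}(\beta_Z\|\mathsf u_Z)\le2\eta\,\mathrm{KL}(\beta\|\mathsf u).$$

*Proof.* Let $f=d\beta/d\mathsf u$, and let $f_Z$ be the average of $f$ over the permutations of $x\setminus Z$. The two relative entropies are $\mathbb E_{\mathsf u}[f_Z\ln f_Z]$ and $\mathbb E_{\mathsf u}[f\ln f]$.

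For a transposition $\tau$ of $x$, put
$$I_\tau(g)=\tfrac12\mathbb E_{\mathsf u}\big[(g-g\circ\tau)(\ln g-\ln g\circ\tau)\big].$$
This functional is nonnegative and convex. Let $\mathcal Lg=\sum_\tau(g\circ\tau-g)$. For every density $g$, the function $e^{\omega\mathcal L}g$ is positive for $\omega>0$ and tends to $1$ as $\omega\to\infty$. Differentiating its entropy gives
$$\mathbb E_{\mathsf u}[g\ln g]=\int_0^\infty\sum_\tau I_\tau(e^{\omega\mathcal L}g)\,d\omega.\tag{2}$$

If $\tau$ moves no element of $Z$, then $I_\tau(g_Z)=0$. The sum of $I_\tau$ over the remaining transpositions is convex and invariant under permutations of $x\setminus Z$. Therefore
$$\sum_\tau I_\tau(g_Z)\le\sum_{\tau\text{ meets }Z}I_\tau(g).$$
The expectation of the right side over $Z$ is at most $2\eta\sum_\tau I_\tau(g)$. Since $\mathcal L$ commutes with all permutations, $e^{\omega\mathcal L}f_Z=(e^{\omega\mathcal L}f)_Z$. Take $g=e^{\omega\mathcal L}f$ and integrate using (2). ∎

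## 3 Proof of Theorem 1.1

We work with a general $(\ell,\alpha\ell)$-walk $G$. The structure of the Johnson graph is used only in Lemma 3.6. Set
$$L=\alpha r,\qquad t=4\left\lceil 4\alpha^{-1}\ln(8\cdot10^4r)\right\rceil,$$
$$\delta_0=\tfrac12e^{-4L(2t+1)},\qquad\delta_1=\delta_0^3/128,\qquad\xi=\delta_1^2/2.$$
We have $c\ge e^{-L}$, $L\le r$ and $\alpha t=O(\log 2r)$. In particular $\xi\ge(2r)^{-O(r)}$.

### 3.1 The Algorithm

For a bridge, let $\pi$ be the composition of the constraints along the path from $z$ through $m$ to $y$. Given a set of vertices $U$, the *score* of an assignment $F$ is
$$\Pr\big[\pi(F(z))=F(y),\ \ F\text{ satisfies }(y,y'),\ \ y,y'\in U\big].$$
The subroutine Round, described in Section 3.6, rounds an SoS relaxation of the maximum score.

**Algorithm 3.1.** Start with $U=V$. While $\mu(U)\ge1-c/32$, do the following.

1. For every link $G_a$ with $U\cap V_a\ne\emptyset$ and every admissible $k$, run Round on the $(t,k)$-bridges of $G_a$. This gives an assignment $F_{a,k}$ to $V_a$.
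2. Define its *gain* as the probability that a step $(x,b,y)$ of $G$ has $a\subseteq b$, has $x,y\in U$, and is satisfied by $F_{a,k}$.
3. Choose $(a,k)$ maximizing the gain divided by $\mu(U\cap V_a)$. Label $U\cap V_a$ according to $F_{a,k}$, and remove these vertices from $U$.

Label the remaining vertices arbitrarily.

### 3.2 Analysis of Algorithm 3.1

#### 3.2.1 Lemmas to be Proven Later

The first lemma selects a link.

**Lemma 3.2.** *Let $F^*$ have value at least $c$, and let $\mu(U)\ge1-c/32$. There is a link $G_a$ with $\rho_{|a|}\ge e^{-4L}$ and a weight $h$ on $G_a$ such that:*

1. *$h$ is positive only on edges satisfied by $F^*$.*
2. *$h$ is $\alpha$-mobile and has eigenvalue at least $e^{-4L}$.*
3. *A tilted step has both endpoints in $U$ with probability at least $3/4$.*

The next two lemmas apply to any $(\ell',s)$-walk with $s\ge\alpha\ell'$, and hence to every link of $G$. In both, $h$ is an $\alpha$-mobile weight with eigenvalue $\lambda\ge e^{-4L}$.

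**Lemma 3.3.** *Let $\nu_m$ be the law of $W_t$ for the tilted walk started at $m$. Then*
$$\mathbb E_{m\sim\phi^2\mu}\,\mathrm{TV}(\nu_m,\theta_t(m))\le0.03.$$

**Lemma 3.4.** *Suppose that all $(t,k)$-bridges have correlation at most $\xi$. Let $E'$ be a set of edges such that a tilted step lies in $E'$ with probability at least $3/4$. Then for some $k$, with probability at least $\delta_1$, a $(t,k)$-bridge has $h>0$ on all its edges and has its last edge in $E'$.*

The last two lemmas concern rounding and the correlation of bridges.

**Lemma 3.5.** *Suppose that the $(t,k)$-bridges of a walk have correlation at most $\xi$, and that some assignment has score at least $\delta_1$. Then Round finds an assignment for which a random edge is satisfied and has both endpoints in $U$ with probability at least $\xi^2$. Round runs in time polynomial in the instance size, $2^\ell$ and $r$.*

**Lemma 3.6.** *In every link of $J(n,\ell,\alpha\ell)$, the $(t,k)$-bridges have correlation at most $(2\alpha t+1)\ell/(n-\ell)$.*

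#### 3.2.2 The Analysis

**Proposition 3.7.** *Suppose that in every link of $G$, all $(t,k)$-bridges have correlation at most $\xi$. If $\mathrm{val}(\Psi)\ge c$, then Algorithm 3.1 finds an assignment of value at least $\frac c{32}e^{-4L}\xi^2\ge(2r)^{-O(r)}$. It runs in time polynomial in the instance size, $2^\ell$ and $r$.*

*Proof.* Fix an optimal assignment $F^*$ and an iteration of the loop. Take $a$ and $h$ from Lemma 3.2. Apply Lemma 3.4 in $G_a$, with $E'$ the set of edges inside $U$.

If $F^*$ satisfies every edge of a bridge, then $\pi(F^*(z))=F^*(y)$. Hence for some $k$, the score of $F^*$ in $G_a$ is at least $\delta_1$. By Lemma 3.5, the gain of $F_{a,k}$ is at least
$$\mu(V_a)\,\rho_{|a|}\,\xi^2\ge\mu(U\cap V_a)\,e^{-4L}\xi^2.$$

Thus the gain in each iteration is at least $e^{-4L}\xi^2$ times the measure removed. Different iterations count disjoint sets of edges, and labels are never changed. The total measure removed exceeds $c/32$, which gives the claimed value.

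There are at most $|V|$ iterations, and each makes at most $|V|2^\ell(\ell+1)$ calls to Round. ∎

*Proof of Theorem 1.1.* If $C$ is large enough and $n\ge(2r)^{Cr}\ell$, then Lemma 3.6 verifies the hypothesis of Proposition 3.7. Both $2^\ell$ and $r$ are then at most $\binom n\ell$, which gives the running time. ∎

### 3.3 Proof of Lemma 3.2: Choosing the Link

Define a weight on $G$ as follows. On edges violated by $F^*$, set $h=0$. On satisfied edges inside $U$, set $h=1$. On the other satisfied edges, set $h=e^{-16L}$.

Edges with an endpoint outside $U$ have measure at most $c/16$, so they make up at most a $1/16$ fraction of the satisfied edges. By Jensen's inequality,
$$\lambda_\emptyset\ge\mathbb E[h]\ge ce^{-L}\ge e^{-2L}.$$

Choose $a$ to maximize $\lambda_ae^{\alpha|a|/2}$. Since $\lambda_a\le\rho_{|a|}\le e^{-\alpha|a|}$,
$$\lambda_\emptyset\le\lambda_ae^{\alpha|a|/2}\le\lambda_a^{1/2}.$$
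Hence $\rho_{|a|}\ge\lambda_a\ge e^{-4L}$.

Restrict $h$ to $G_a$. For $a'$ disjoint from $a$, the operator indexed by $a'$ in the link has norm $\lambda_{a\cup a'}/\rho_{|a|}$. In particular, the eigenvalue in the link is at least $\lambda_a\ge e^{-4L}$. Maximality of $a$ gives $\lambda_{a\cup\{i\}}\le e^{-\alpha/2}\lambda_a$ for all $i\notin a$, so the restricted weight is $\alpha$-mobile.

Finally, (1) applied in the link gives $16L\cdot\Pr_h[h<1]\le4L$. This proves item 3. ∎

### 3.4 Proof of Lemma 3.3: The Survivors Are Almost Uniform

In this section and the next, we write $\ell$ for $\ell'$, so that $s\ge\alpha\ell$. Put
$$v=t/4,\qquad u=2v,\qquad\eta=e^{-\alpha v/2}.$$
We have $K\le4\alpha r$, and $we^{-w/4}\le2$ for all $w\ge0$. The choice of $t$ therefore gives
$$Kv\eta\le8re^{-\alpha v/4}\le10^{-4},\qquad\eta\le10^{-4}.\tag{3}$$

The first claim says that the tilt has little effect on a sparse random set.

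**Claim 3.8.** *Let $x_0\sim\phi^2\mu$. Let $Z\subseteq x_0$ be a random set that, given $x_0$, is independent of the tilted walk and contains each element with probability at most $\eta'$. Then for every $j\ge1$,*
$$\mathbb E_{x_0,Z}\,\mathrm{KL}\big(\mathrm{law}(Z\cap W_j\mid x_0,Z)\,\big\|\,\theta_j(Z)\big)\le2\eta'Kj.$$

*Proof.* Let $Z_0=Z$ and $Z_i=Z\cap W_i$. Compare the process $(Z_i)$ with the Markov chain whose kernel is $\theta_1$. By data processing, the chain rule and convexity, the left side is at most
$$\sum_{i=1}^j\mathbb E\,\mathrm{KL}\big(\mathrm{law}(Z_i\mid Z,x_0,b_1,\dots,x_{i-1})\,\big\|\,\theta_1(Z_{i-1})\big).$$

Condition on the walk up to $x_{i-1}$. The set $Z_{i-1}\subseteq x_{i-1}$ still contains each element with probability at most $\eta'$. It is independent of $b_i\sim\beta_{x_{i-1}}$, and $Z_i=Z_{i-1}\cap b_i$. By Lemma 2.1, stationarity and (1), each term is at most $2\eta'K$. ∎

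Let $q_{j,i}(x)=\Pr_h[i\in W_j\mid x_0=x]$. Call $i$ *heavy at $x$* if $q_{u,i}(x)>\eta$. The second claim says that heavy elements rarely survive. It is the only place where mobility is used.

**Claim 3.9.** *We have*
$$\mathbb E_{x\sim\phi^2\mu}\sum_{i\text{ heavy at }x}q_{u,i}(x)\le8Kv\eta.$$

*Proof.* Norms and expectations are with respect to $\phi^2\mu$. In an ordinary walk, an element survives $v$ steps with probability $p=(1-s/\ell)^v\le\eta^2$. If $p=0$ the claim is trivial, so assume $p>0$.

Apply Claim 3.8 with $Z$ a uniform singleton in $x_0$ and $\eta'=1/\ell$. Writing $d$ for binary relative entropy, we obtain
$$\mathbb E_x\sum_{i\in x}d(q_{v,i}(x)\|p)\le2Kv.$$
We have $d(q\|p)\ge q\ln(q/p)-q$. If $q>\eta/2$, then $q/p\ge1/(2\eta)\ge e^2$, so $d(q\|p)\ge q$. Hence the functions $f_i=q_{v,i}\cdot1[q_{v,i}>\eta/2]$ satisfy
$$\sum_i\|f_i\|_2^2\le\sum_i\mathbb E f_i\le2Kv.$$

Let $P_if(x)=\mathbb E_h[1_{i\in b}f(y)\mid x]$. On the support of $\phi$, we have $\phi P_if=\lambda^{-1}T_{\{i\}}(\phi f)$. Mobility therefore gives $\|P_i\|\le e^{-\alpha/2}$, and so $\|P_i^v\|^2\le\eta^2$. By the Markov property,
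$$q_{u,i}=P_i^vq_{v,i}\le\eta/2+P_i^vf_i.$$
Wherever $q_{u,i}>\eta$, we have $P_i^vf_i>\eta/2$, and thus
$$q_{u,i}\le2P_i^vf_i\le\frac4\eta(P_i^vf_i)^2.$$
The quantity in the claim is therefore at most $\frac4\eta\cdot\eta^2\cdot2Kv$. ∎

We now prove the lemma. Split the tilted walk of length $t=2u$ at its midpoint $x_u$. Let $W'$ and $W''$ be the survivors of the two halves, so that $W_t=W'\cap W''$. We replace each half in turn by an ordinary walk.

**Replacing the second half.** Given $x_u$, the reversed first half and the second half are independent tilted walks. In particular, $\Pr[i\in W'\mid x_u]=q_{u,i}(x_u)$.

Let $Z$ consist of the elements of $W'$ that are not heavy at $x_u$. Claim 3.9 gives $\Pr[Z\ne W']\le8Kv\eta$. Moreover, $Z$ satisfies the hypothesis of Claim 3.8 for the second half, with $\eta'=\eta$. By Pinsker's inequality and Jensen's inequality,
$$\mathbb E\,\mathrm{TV}\big(\mathrm{law}(W_t\mid\text{first half}),\ \theta_u(W')\big)\le8Kv\eta+\sqrt{\eta Ku}.$$
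Define the mixture $\bar\nu_m=\mathbb E_h[\theta_u(W')\mid x_0=m]$. By convexity, the same bound holds for $\mathbb E_m\mathrm{TV}(\nu_m,\bar\nu_m)$.

**Replacing the first half.** Given $x_0=m$, sample $Z'\sim\theta_u(m)$ independently of the walk. Then $\bar\nu_m$ is the law of $Z'\cap W'$, and $\theta_t(m)=\mathbb E_{Z'}\theta_u(Z')$. Each element lies in $Z'$ with probability at most $e^{-\alpha u}\le\eta$. Claim 3.8 and Pinsker's inequality give
$$\mathbb E_m\mathrm{TV}(\bar\nu_m,\theta_t(m))\le\sqrt{\eta Ku}.$$

By (3), the sum of the two bounds is $8Kv\eta+2\sqrt{2Kv\eta}\le0.03$. ∎

### 3.5 Proof of Lemma 3.4: Many Bridges Are Satisfied

Write $\theta_m$ for $\theta_t(m)$. Let $\nu'_m(B)$ be the probability that the tilted walk from $m$ has $W_t=B$ and takes step $t+1$ in $E'$. Thus $\nu'_m\le\nu_m$. By stationarity, the total mass of $\nu'_m$ is at least $3/4$ on average over $m\sim\phi^2\mu$.

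On the support of $\theta_m$, define
$$f_m=\min\{1,\nu_m/\theta_m\},\qquad g_m=\min\{1,\nu'_m/\theta_m\}.$$
Lemma 3.3 and the inequality $(\nu'_m-\theta_m)_+\le(\nu_m-\theta_m)_+$ give
$$\mathbb E_m\mathbb E_{A\sim\theta_m}[1-f_m(A)]\le0.03,\qquad\mathbb E_m\mathbb E_{B\sim\theta_m}[1-g_m(B)]\le0.28.$$

Sample $k$ from the law of $|W_t|$ in an ordinary walk. By Markov's inequality, $\Pr[k>\ell/2]\le2e^{-\alpha t}\le0.01$. When $k\le\ell/2$, sample uniform disjoint $k$-subsets $A,B$ of $m$. Each of them has law $\theta_m$ conditioned on its size. Since $fg\ge1-(1-f)-(1-g)$ for $f,g\in[0,1]$,
$$\mathbb E\big[1_{k\le\ell/2}\,f_m(A)g_m(B)\big]\ge0.99-0.03-0.28>\tfrac12 .$$
Hence there is an admissible $k$ such that
$$\mathbb E_{m\sim\phi^2\mu}\,\mathbb E_{A,B}\left[\frac{\nu_m(A)}{\theta_m(A)}\cdot\frac{\nu'_m(B)}{\theta_m(B)}\right]\ge\frac12.\tag{4}$$

A tilted path of length $j$ from $m$ has density
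$$\lambda^{-j}\,\frac{\phi(x_j)}{\phi(m)}\prod_{i=1}^jh(x_{i-1},x_i)$$
with respect to the ordinary path. Each ratio in (4) is a conditional expectation of this density, given the survivors. For the second ratio, $j=t+1$ and the density is multiplied by the indicator that the last step lies in $E'$.

The two factors $1/\phi(m)$ cancel the factor $\phi(m)^2$ in the law of $m$. Let $\chi$ be the indicator of the event in the lemma. Since $h\le1_{h>0}$, we conclude that
$$\mathbb E_{\text{bridge}}\big[\phi(z)\,\chi\,\phi(y')\big]\ge\tfrac12\lambda^{2t+1}\ge\delta_0.\tag{5}$$

It remains to remove $\phi$. Let $\kappa=8/\delta_0$ and $\phi_>=\phi\cdot1[\phi>\kappa]$. Then $\mathbb E_\mu\phi_>\le1/\kappa$ and $\mathbb E_\mu\phi\le1$. The correlation bound gives
$$\mathbb E[\phi_>(z)\phi(y')]\le1/\kappa+\xi\le\delta_0/4,$$
and the same bound holds for $\mathbb E[\phi(z)\phi_>(y')]$. Thus the left side of (5) is at most $\kappa^2\mathbb E\chi+\delta_0/2$. It follows that $\mathbb E\chi\ge\delta_0^3/128=\delta_1$. ∎

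### 3.6 Proof of Lemma 3.5: Rounding

**The relaxation.** Introduce Boolean variables $X_{x,\sigma}$, with exactly one label $\sigma$ for each vertex $x$. For an edge $e=(y,y')$, put
$$Y_{e,\tau}=1[y,y'\in U]\,X_{y,\tau}X_{y',\pi_{yy'}(\tau)}.$$
The score is the cubic polynomial $\mathbb E_{\text{bridge}}\sum_\sigma X_{z,\sigma}Y_{e,\pi(\sigma)}$.

Its coefficients can be computed efficiently. For each starting vertex $m$ and starting label, run a dynamic program for $t$ steps. The state consists of the current vertex, the current survivors and the propagated label. Then sum over $m$, its label, and the pairs $A,B$.

Round maximizes the score over degree-six pseudoexpectations $\widetilde{\mathbb E}$. The optimum is at least $\delta_1$. As usual, we suppress the exponentially small numerical error in solving the semidefinite program.

For every pair $(z,\sigma)$ with $\widetilde{\mathbb E}X_{z,\sigma}>0$, consider labelling the vertices independently, giving $x$ the label $\tau$ with probability
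$$\widetilde{\mathbb E}[X_{z,\sigma}X_{x,\tau}]\big/\widetilde{\mathbb E}[X_{z,\sigma}].$$
Round derandomizes each such labelling by conditional expectations. It returns the one that satisfies the most edge weight inside $U$.

**Analysis.** A degree-six pseudoexpectation gives consistent distributions on the labels of any three vertices. It also gives Gram vectors $\mathbf x_{z,\sigma}$ and $\mathbf y_{e,\tau}$ for the polynomials $X_{z,\sigma}$ and $Y_{e,\tau}$. For fixed $z$ and $e$, write
$$p_\sigma=\|\mathbf x_{z,\sigma}\|^2,\qquad p'_\tau=\|\mathbf y_{e,\tau}\|^2,\qquad p_{\sigma\tau}=\langle\mathbf x_{z,\sigma},\mathbf y_{e,\tau}\rangle.$$
These are probabilities of events in the distribution on $z,y,y'$. In particular $0\le p_{\sigma\tau}\le p'_\tau$, and each of the three families sums to at most $1$.

Omitting zero vectors, define
$$\mathbf X_z=\sum_\sigma\frac{\mathbf x_{z,\sigma}^{\otimes2}}{\|\mathbf x_{z,\sigma}\|},\qquad\mathbf Y_e=\sum_\tau\frac{\mathbf y_{e,\tau}^{\otimes2}}{\|\mathbf y_{e,\tau}\|}.$$
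The terms of each sum are orthogonal, so both vectors have norm at most $1$. For every permutation $\pi$, Cauchy–Schwarz gives
$$\langle\mathbf X_z,\mathbf Y_e\rangle=\sum_{\sigma,\tau}\frac{p_{\sigma\tau}^2}{\sqrt{p_\sigma p'_\tau}}\ \ge\ \frac{\big(\sum_\sigma p_{\sigma\pi(\sigma)}\big)^2}{\sum_\sigma\sqrt{p_\sigma p'_{\pi(\sigma)}}}\ \ge\ \Big(\sum_\sigma p_{\sigma\pi(\sigma)}\Big)^2.$$
By Jensen's inequality, $\mathbb E_{\text{bridge}}\langle\mathbf X_z,\mathbf Y_e\rangle\ge\delta_1^2$. Apply the correlation bound to each coordinate and sum using Cauchy–Schwarz. For *independent* $z$ and $e$, this yields
$$\mathbb E\langle\mathbf X_z,\mathbf Y_e\rangle\ge\delta_1^2-\xi=\xi.$$

Since $\sum_{\sigma,\tau}p_{\sigma\tau}^2/p'_\tau\le1$, another application of Cauchy–Schwarz gives $\langle\mathbf X_z,\mathbf Y_e\rangle^2\le\sum_{\sigma,\tau}p_{\sigma\tau}^2/p_\sigma$. Therefore
$$\mathbb E_z\sum_\sigma p_\sigma\ \mathbb E_e\sum_\tau\Big(\frac{p_{\sigma\tau}}{p_\sigma}\Big)^2\ge\xi^2.$$

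The innermost sum is zero unless $e$ lies inside $U$. If it does, the sum is a lower bound on the probability that the labelling indexed by $(z,\sigma)$ satisfies $e$. This also holds when $e$ is a loop. Some $(z,\sigma)$ therefore achieves at least $\xi^2$. ∎

### 3.7 Proof of Lemma 3.6: Bridges in the Johnson Graph

A link is again a Johnson graph. Its vertices have $\ell'\le\ell$ elements and omit $n-\ell$ elements.

Place the elements of $m$ in $\ell'$ slots. A step chooses $s$ uniformly random slots and refills them with uniformly random elements from outside the current vertex. Conditioning on the survivors affects only the choice of slots.

Since $A\cap B=\emptyset$, every element of $z\cap y$ was inserted during at least one of the two walks. There are $2ts$ insertions. Each lies in the endpoint of the other walk with probability at most $\ell'/(n-\ell)$. Hence
$$\mathbb E|z\cap y|\le\frac{2ts\ell'}{n-\ell}.$$

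The operator $Qf(z)=\mathbb E[f(y)\mid z]$ is self-adjoint and commutes with permutations of the ground set. We bound its eigenvalues by path coupling [BD97]. Let $\mathrm{Lip}(f)$ be the largest change in $f$ caused by a transposition. For $i\in z$ and $j\notin z$, applying $(i\,j)$ to both $z$ and $y$ gives
$$|Qf(z)-Qf((i\,j)z)|\le\mathrm{Lip}(f)\big(\Pr[i\in y\mid z]+\Pr[j\in y\mid z]\big).$$
By symmetry, the first probability equals $\mathbb E|z\cap y|/\ell'$ and the second is at most $\ell'/(n-\ell)$. Thus
$$\mathrm{Lip}(Qf)\le\frac{2ts+\ell}{n-\ell}\,\mathrm{Lip}(f).$$
A nonconstant eigenfunction has $\mathrm{Lip}(f)>0$, so its eigenvalue is at most this factor in absolute value. ∎

## 4 Unique Games on High-Dimensional Expanders

A weighted complex $\mathcal X$ is given by a distribution on $d$-element sets, whose subsets are called faces. Let $(w_1,\dots,w_d)$ be a random such set in uniformly random order. The complex is a *two-sided $\gamma$-local-spectral expander* if, for every $0\le j\le d-2$ and every value of $(w_1,\dots,w_j)$, the conditional correlation of $w_{j+1}$ and $w_{j+2}$ is at most $\gamma$. This is the usual eigenvalue condition on all links.

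In both walks of Theorem 1.2, $x=\{w_1,\dots,w_\ell\}$ and $b=\{w_{s+1},\dots,w_\ell\}$.

- In the *down-up walk*, $y$ is a conditionally independent copy of $x$ given $b$.
- In the *partial swap walk*, which needs $d\ge\ell+s$, we have $y=b\cup\{w_{\ell+1},\dots,w_{\ell+s}\}$.

Both are $(\ell,s)$-walks. Their links are walks of the same kind on links of $\mathcal X$, which are again $\gamma$-local-spectral expanders.

**Lemma 4.1.** *For both walks, the $(t,k)$-bridges have correlation at most $4t\ell^2\gamma$.*

*Proof.* We first recall the swap-walk bound of [DD19] (see also [AJT19]). For disjoint index sets $I,J$, conditioned on any values of any other coordinates,
$$\mathrm{cor}(w_I;w_J)\le|I||J|\gamma.\tag{6}$$
Indeed, the law of total covariance gives
$$\mathrm{cor}(Y;(Y',Y''))\le\mathrm{cor}(Y;Y')+\max_{y'}\mathrm{cor}(Y;Y''\mid Y'=y'),$$
and (6) follows by induction on $|I|+|J|$.

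We now work with functions of $(w_1,\dots,w_\ell)$, as in [GLL22]. Let $E_R$ be conditional expectation given the slots outside $R\subseteq[\ell]$. For $|R|=s$, let $M_R$ be the operator of a step that refills the slots in $R$ in random order. It is a self-adjoint contraction.

For the down-up walk, $M_R=E_R$. For the swap walk, (6) conditioned on the slots outside $R$ gives $\|M_R-E_R\|\le s^2\gamma$. Next, condition on the slots outside $S\cup R$ and apply (6) to $S\setminus R$ and $R\setminus S$. This gives $\|E_SE_R-E_{S\cup R}\|\le\ell^2\gamma$. By induction,
$$\big\|M_{R_1}\cdots M_{R_{2t}}-E_{R_1\cup\dots\cup R_{2t}}\big\|\le4t\ell^2\gamma.$$

Sample a bridge with $m$ in random order. The sets of refilled slots are independent of this ordered vertex. Given these sets, the operator linking $z$ to $y$ is a product of the above form. Since $A\cap B=\emptyset$, the sets cover $[\ell]$, and $E_{[\ell]}$ is the expectation operator. Averaging over the sets proves the lemma. ∎

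*Proof of Theorem 1.2.* We have $t=O(\alpha^{-1}\log2r)$, so the assumption on $\gamma$ gives $4t\ell^2\gamma\le\xi$ for large enough $C$. Apply Lemma 4.1 in every link, and then Proposition 3.7. The complex has at least $2^\ell$ faces, and $r\le1+\ell\ln(1/c)$, so the running time is polynomial in the input length. ∎

## 5 An Approximation Scheme for Constant $\ell$

We now prove Theorem 1.3. The proof extends entropy-based conditioning [RT12, YZ14] by rounding in order of set size. This order is modelled on the Aldous–Hoover representation of exchangeable arrays (see [AT10]).

### 5.1 The Relaxation

Let $\eta=(\delta/2^{\ell+1})^2$, and let $M$ be given by Claim 5.1 below. If $n<4\ell M/\min\{\delta,1\}$, solve the instance by exhaustive search.

Otherwise, solve the following Sherali–Adams linear program. For every $Q\subseteq[n]$ with $|Q|\le M$, it has a distribution $\mathcal D_Q$ on labellings of $\binom Q\ell$, and these distributions are consistent under restriction. It maximizes the average, over edges $(x,y)$, of the probability that $\mathcal D_{x\cup y}$ satisfies $(x,y)$. Its optimum is at least $\mathrm{val}(\Psi)$.

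For disjoint sets $S,\Gamma\subseteq[n]$, split the labels of the vertices $x\subseteq S\cup\Gamma$ into two lists:

- $\mathrm{In}(S,\Gamma)$ lists the labels of those $x$ with $S\subseteq x$.
- $\mathrm{Out}(S,\Gamma)$ lists the remaining labels.

Order $[n]$ randomly. Let $\Gamma_m$ be the first $m$ elements and $S$ the last $k$ elements. For $m\le m'\le M-\ell$, define
$$e_k(m,m')=\mathbb E\,H\big(\mathrm{In}(S,\Gamma_m)\mid\mathrm{Out}(S,\Gamma_{m'})\big).$$
Here $H$ is Shannon entropy under the local distribution, and the expectation is over the ordering. This quantity lies in $[0,2^m\ln|\Sigma|]$ and is nonincreasing in $m'$.

**Claim 5.1.** *There is $M=M(\ell,|\Sigma|,\eta)$ such that every solution admits integers $0=m_\ell\le\dots\le m_0\le M-3\ell$ with*
$$e_k(m_k,m_{k-1})-e_k(m_k,m_0+2\ell)\le\eta\qquad(1\le k\le\ell).\tag{7}$$

*Proof.* Let $B_0(m)=m$. To define $B_k(m)$, set $n_0=m$ and $n_{j+1}=B_{k-1}(n_j)+2\ell$. Let $B_k(m)=n_J$, where $J=1+\lceil2^m\ln|\Sigma|/\eta\rceil$. Take $M=B_\ell(0)+3\ell$.

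We prove the following by induction on $k$. Given $m_k$ with $B_k(m_k)\le M-\ell$, one can choose $m_k\le\dots\le m_0\le B_k(m_k)$ satisfying (7) at levels $1,\dots,k$. The case $k=0$ is trivial.

For $k\ge1$, take the sequence $(n_j)$ starting at $m_k$. Some $j<J$ satisfies $e_k(m_k,n_j)-e_k(m_k,n_{j+1})\le\eta$. Set $m_{k-1}=n_j$ and apply the induction hypothesis. Then $m_0+2\ell\le n_{j+1}$, so (7) holds at level $k$ by monotonicity. ∎

### 5.2 The Rounding and Its Analysis

The algorithm tries every sequence $(m_k)$ and keeps the best assignment. We analyze the sequence from Claim 5.1.

Sample the ordering of $[n]$. For each $S$ disjoint from $\Gamma_{m_0}$ with $|S|\le\ell$, put $Y_S=\mathrm{In}(S,\Gamma_{m_{|S|}})$. Process these sets in order of increasing size. Using fresh randomness, sample $Y_S$ from its conditional law under $\mathcal D_{S\cup\Gamma_{m_0}}$ given $(Y_{S'})_{S'\subsetneq S}$. If the condition has probability zero, choose $Y_S$ arbitrarily.

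For $|S|=\ell$, the variable $Y_S$ is the label of the vertex $S$. Vertices that meet $\Gamma_{m_0}$ are labelled arbitrarily.

Let $Q$ be a random $(\ell+s)$-set disjoint from $\Gamma_{m_0}$. Order its subsets of size at most $\ell$ by increasing size, and denote this order by $\prec$. Compare the law of $(Y_S)_{S\subseteq Q}$ under $\mathcal D_{Q\cup\Gamma_{m_0}}$ with its law in the algorithm. By the chain rule, the relative entropy of the first from the second equals
$$\sum_S\Big[H\big(Y_S\mid(Y_{S'})_{S'\subsetneq S}\big)-H\big(Y_S\mid(Y_{S'})_{S'\prec S}\big)\Big].$$
The term for $S=\emptyset$ vanishes. For $|S|=k\ge1$, we make two observations.

1. The variables $(Y_{S'})_{S'\subsetneq S}$ determine $\mathrm{Out}(S,\Gamma_{m_{k-1}})$. Indeed, the label of a vertex $x$ in that list appears in $Y_{x\cap S}$.
2. The list $\mathrm{Out}(S,\Gamma_{m_0}\cup(Q\setminus S))$ determines $(Y_{S'})_{S'\prec S}$. Indeed, no $S'\prec S$ contains $S$.

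Hence the average term with $|S|=k$ is at most
$$e_k(m_k,m_{k-1})-e_k(m_k,m_0+\ell+s-k)\le\eta.$$
There are at most $4^\ell$ terms. By Pinsker's inequality, the expected total variation distance between the two laws is at most $2^\ell\sqrt\eta=\delta/2$.

A random edge meets $\Gamma_{m_0}$ with probability at most $2\ell M/n\le\delta/2$. Conditioned on avoiding $\Gamma_{m_0}$, it is distributed as a random edge inside $Q$, and its marginal distribution is still uniform. The expected value of the output is therefore at least $\mathrm{val}(\Psi)-\delta$. The running time is $n^{O(M)}$ times a function of $M$ and $|\Sigma|$. ∎

## References

- [AJT19] V. L. Alev, F. G. Jeronimo, M. Tulsiani. Approximating constraint satisfaction problems on high-dimensional expanders. FOCS 2019.
- [AKK+08] S. Arora, S. Khot, A. Kolla, D. Steurer, M. Tulsiani, N. Vishnoi. Unique games on expanding constraint graphs are easy. STOC 2008.
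- [ALWZ21] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. Annals of Mathematics, 2021.
- [AT10] T. Austin, T. Tao. Testability and repair of hereditary hypergraph properties. Random Structures & Algorithms, 2010.
- [BBK+21] M. Bafna, B. Barak, P. Kothari, T. Schramm, D. Steurer. Playing unique games on certified small-set expanders. STOC 2021.
- [BCLM11] F. Barthe, D. Cordero-Erausquin, M. Ledoux, B. Maurey. Correlation and Brascamp–Lieb inequalities for Markov semigroups. IMRN, 2011.
- [BD97] R. Bubley, M. Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. FOCS 1997.
- [BHKL22] M. Bafna, M. Hopkins, T. Kaufman, S. Lovett. High dimensional expanders: eigenstripping, pseudorandomness, and unique games. SODA 2022.
- [BM24] M. Bafna, D. Minzer. Solving unique games over globally hypercontractive graphs. CCC 2024. Numbering refers to arXiv:2304.07284.
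- [BRS11] B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
- [CLL06] E. Carlen, E. Lieb, M. Loss. An inequality of Hadamard type for permanents. Methods and Applications of Analysis, 2006.
- [DD19] Y. Dikstein, I. Dinur. Agreement testing theorems on layered set systems. FOCS 2019.
- [GLL22] T. Gur, N. Lifshitz, S. Liu. Hypercontractivity on high dimensional expanders. STOC 2022.
- [IKW12] R. Impagliazzo, V. Kabanets, A. Wigderson. New direct-product testers and 2-query PCPs. SIAM Journal on Computing, 2012.
- [Kho02] S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
- [KLLM21] P. Keevash, N. Lifshitz, E. Long, D. Minzer. Global hypercontractivity and its applications. arXiv:2103.04604.
- [KM15] M. Karpinski, R. Markó. On the complexity of nondeterministically testable hypergraph parameters. arXiv:1503.07093.
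- [KMMS18] S. Khot, D. Minzer, D. Moshkovitz, M. Safra. Small set expansion in the Johnson graph. ECCC TR18-078.
- [MM10] K. Makarychev, Y. Makarychev. How to play unique games on expanders. WAOA 2010.
- [Ope26] OpenAI. The Unique Games Theorem. Preprint, September 2026.
- [Par64] W. Parry. Intrinsic Markov chains. Transactions of the AMS, 1964.
- [RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
- [YZ14] Y. Yoshida, Y. Zhou. Approximation schemes via Sherali–Adams hierarchy for dense constraint satisfaction problems and assignment problems. ITCS 2014.
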